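\documentclass[11pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Mem}{\mathsf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\mem}{mem}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}

\title{On the amortized complexity of streaming algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

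\begin{abstract}
Aden-Ali, Han, Nelson and Yu~\cite{AHNY22} showed that, for most parameters, $k$ approximate counters require $\Omega(k)$ times the memory of one. Like other results of this kind, theirs rests on an information lower bound tailored to the problem. Is there a general reason that streaming algorithms cannot share memory? For streams of $n$ independent updates, Rao and Sinha~\cite{RS16} proved a direct sum theorem for all functions, but it loses a factor of $n$.

We reduce the loss to $O(\log n)$. If a function requires average memory $s$ under a product distribution, then $k$ copies require $\Omega(k(s/\log n-O(1)))$ bits, with nearly the same error probability per copy. The proof is a compression theorem: the information cost of Braverman, Garg and Woodruff~\cite{BGW20} determines the average memory of every function up to a logarithmic factor. We also show that independence is necessary. For correlated or worst-case updates, there is a problem for which one copy needs $\Omega(n/\log n)$ bits, while $n$ copies need only $O(\log n)$ bits each.
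\end{abstract}

\section{Introduction}
Streaming algorithms are often run in bulk, with one small summary for each of many streams. This was already the purpose of Morris' approximate counter~\cite{Morris78}. After Nelson and Yu~\cite{NY22} determined the cost of a single counter, Aden-Ali, Han, Nelson and Yu~\cite{AHNY22} asked whether many counters can be stored more cheaply together than apart. They proved that this is impossible for most parameters, and Wang~\cite{Wang24} later proved a tight bound for deterministic counters. Similar results hold for computing the majorities of many streams of random bits~\cite{BGW20,BGL24}. Each of these proofs is specific to its problem, which leaves the general question:

\medskip
{\it\noindent Does a \textbf{direct sum theorem} hold for streaming memory? That is, if one instance of a problem needs $s$ bits, must $k$ instances need about $ks$ bits?}
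\medskip

The standard approach, which goes back to \cite{CSWY01}, replaces memory by information. Braverman, Garg and Woodruff~\cite{BGW20} defined an information cost for streaming algorithms on independent updates. It is at most the memory, and it adds up over independent instances. An information lower bound for one instance therefore lifts to $k$ instances. A \emph{memory} lower bound does not, and this is why the single-counter bound had to be proved again, by a different method, in \cite{AHNY22}. What is missing is a compression theorem that turns low information into low memory. In two-party communication, Barak, Braverman, Chen and Rao~\cite{BBCR13} proved such a theorem for product distributions with a polylogarithmic loss. For general distributions, information and communication can be exponentially far apart~\cite{GKR16}.

Rao and Sinha~\cite{RS16} took up the question for streams of $n$ independent updates. They showed that if a function needs average memory $s=\Omega(n)$, then $k$ copies need $\Omega(ks/n)$. They also showed that the optimal bound $\Omega(k(s-1))$ would follow from a suitable compression theorem. To our knowledge, their factor $n$ is still the best general bound. It gives nothing for algorithms whose memory is smaller than the length of the stream.

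\medskip
\noindent\textbf{Our Contribution:} We answer the question up to a logarithmic factor. For independent updates, a direct sum theorem holds for every function, with loss $O(\log n)$ in place of $n$. For correlated updates, and hence for worst-case inputs, it fails by a factor of nearly $n$.

\medskip
We work in the read-once branching program model, in which only the memory carried from one update to the next is charged.

\begin{definition}[Streaming algorithm]
An algorithm $\cA$ reads updates $X=(X_1,\dots,X_n)$ from finite alphabets. It starts in a fixed state $M_0$. It computes $M_t$ from $t$, $M_{t-1}$, $X_t$, fresh private coins, and public coins that are always available for free. Its output is a function of $M_n$ and the public coins. For each $t$ and each value of the public coins, the possible states form a finite prefix-free set of binary strings. The \emph{average memory} of $\cA$ on $X\sim\cD$ is
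\[
\mem(\cA,\cD):=\frac1n\sum_{t=1}^n\E|M_t|.
\]
\end{definition}

For a function $f$ with any range, let $\Mem_\delta(f,\cD)$ be the infimum of $\mem(\cA,\cD)$ over algorithms that output $f(X)$ with error probability at most $\delta$. In the $k$-fold problem, $k$ independent streams drawn from $\cD$ arrive in parallel: the $t$th update consists of the $t$th updates of all of them. Each of the $k$ answers must separately have error probability at most $\delta$. Let $\Mem^k_\delta(f,\cD)$ be the corresponding infimum. An $s$-bit data structure that accepts arbitrarily interleaved updates, as in \cite{AHNY22}, solves this problem with $s$ bits. Throughout the paper, logarithms are base $2$ and
\[
L:=\lfloor\log n\rfloor+1 .
\]

\begin{theorem}[Direct sum]\label{thm:ds}
For every function $f$, product distribution $\cD$, integer $k\ge1$, error $\delta\ge0$ and $\eta\in(0,1]$,
\[
\Mem^k_\delta(f,\cD)\ \ge\ \frac{\eta^2k}{300}\left(\frac{\Mem_{(1+\eta)\delta}(f,\cD)}{L}-6\right)
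\qquad\text{and}\qquad
\Mem^k_\delta(f,\cD)\ \ge\ \frac k4\Big(\Mem_{15L\delta}(f,\cD)-6L\Big).
\]
\end{theorem}

The first bound nearly preserves the error. The second loses only a constant factor in memory, at the price of a logarithmic factor in the error. Both follow from a compression theorem for the information cost of \cite{BGW20},
\[
\IC(\cA,\cD):=\sum_{t=1}^n\sum_{j=1}^tI(M_t;X_j\mid M_{j-1}),
\]
where each term is also conditioned on the public coins. This cost always satisfies $\IC(\cA,\cD)/n\le\mem(\cA,\cD)$.

\begin{theorem}[Compression]\label{thm:comp}
For every product distribution $\cD$, algorithm $\cA$ and integer $r\ge1$, there is an algorithm $\cA'$ with
\[
\mem(\cA',\cD)\le 4r\cdot\frac{\IC(\cA,\cD)}{n}+6L
\]
that has the following properties on $X\sim\cD$.
\begin{enumerate}
\item[(a)] If $\cA$ computes a function $f$ with error $\delta$, then $\cA'$ computes $f$ with error at most $(1+\sqrt{8L/r})^2\delta$.
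\item[(b)] If $\cA$ has at most $K$ possible outputs, then for any relation specifying the correct outputs on each input, the success probabilities of $\cA$ and $\cA'$ differ by at most $\sqrt{2KL/r}$.
\item[(c)] If $\cA$ outputs a real number within $\Delta>0$ of $\theta(X)$ with probability $p$, then for every $\gamma\in(0,1]$, the output of $\cA'$ is within $(1+\gamma)\Delta$ of $\theta(X)$ with probability at least $p-\sqrt{6L/(\gamma r)}$.
\end{enumerate}
\end{theorem}

Taking $r=\Theta(\log n)$ shows that the method of \cite{BGW20,AHNY22} is complete up to a logarithmic factor: an average memory lower bound $s\gg\log n$ under a product distribution implies an information lower bound $\Omega(s/\log n)$ per update. Parts (b) and (c) extend this, and the direct sum theorem, to promise problems and to numerical estimation. Relative error is covered by applying (c) to logarithms.

Our last result shows that the restriction to product distributions cannot be removed.

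\begin{theorem}[Correlated updates]\label{thm:sep}
For infinitely many $n$, there is a partial Boolean function $f$ on streams of $n$ updates, each of $\mathrm{poly}(n)$ bits, with the following properties.
\begin{enumerate}
\item[(a)] There is a distribution $\cD$ on the domain of $f$ with $\Mem_{1/3}(f,\cD)=\Omega(n/\log n)$.
\item[(b)] There is a randomized algorithm that never uses more than $O(n\log n)$ bits and, given any $n$ streams from the domain of $f$ in parallel, outputs all $n$ values correctly with probability at least $1-1/n$.
\end{enumerate}
\end{theorem}

\subsection{Preliminaries and notation}
We write $(s,t]$ for $\{s+1,\dots,t\}$, and $X_{(s,t]}$, $X_{\le t}$, $X_{>t}$ for the corresponding parts of a sequence. We use the chain rule, the data processing inequality, and the bound $H(M)\le\E|M|$ for prefix-free $M$. Total variation distance $\TV$ is half the $\ell_1$ distance, and Pinsker's inequality gives $\TV\le\sqrt{\KL/2}$. We also use \emph{superadditivity}: if $U_1,\dots,U_k$ are independent given $S$, then $\sum_iI(U_i;V\mid S)\le I(U_1,\dots,U_k;V\mid S)$. All of these can be found in \cite{CT06}.

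The only other result we need is one-shot channel simulation, which originates in \cite{HJMR10}.

\begin{proposition}[{\cite[Theorem 1 and Section III]{LE18}}]\label{prop:sim}
Let $U,V,S$ be finite random variables. An encoder knows $(U,S)$, a decoder knows $S$, and they share an independent random seed. The encoder can send a codeword from which the decoder produces a sample with conditional law exactly $P_{V\mid U,S}$. For each value of $S$ and of the seed, the codewords are prefix-free, and the expected length is at most $2I(U;V\mid S)+6$.
\end{proposition}
The bound in \cite{LE18} is $I+\log(I+1)+5\le 2I+6$ for constant $S$, where $I=I(U;V)$. The statement above follows by applying it to each value of $S$ and averaging.

\subsection{Proof overview}
A $k$-fold algorithm with $ks$ bits yields a single-stream algorithm $\cA$ with information cost $s$ per update, by simulating the other streams with private coins. The states of $\cA$ are still $ks$ bits long, so the task is to compress them.

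One can encode each transition $M_{t-1}\to M_t$ using Proposition~\ref{prop:sim}. But each codeword is meaningful only given the previous state, so none can be discarded, and a factor $n$ is lost. We would like to replace the codewords for a long interval $(u,t]$ by a short description of its outcome. Channel simulation could do so if we knew the updates in that interval, but they are gone.

Our solution is to invent them. We sample new updates for $(u,t]$ from their posterior distribution given the states $M_u$ and $M_t$, and run $\cA$ on them again with fresh coins. We call this a \emph{replay}. The result is a fictitious history which has exactly the distribution of a real one, so all information bounds continue to apply to it. It depends on the old interval only through $M_t$, so it is cheap to encode. We replay intervals of length about $2^\ell$ about every $2^\ell$ steps. The memory then consists of at most $L$ codewords, and each position is replayed at most $2L$ times.

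A replay changes the current state, so it may change the answer. The variance of the answer due to the coins of $\cA$ is a sum over time steps, and a replay redraws only the share belonging to its interval. However, the changes caused by different replays are not unbiased, so they might add up coherently. We rule this out by pairing two martingales. One runs forward and predicts the output of $\cA$. The other runs backward and estimates the true answer from the fictitious history. Together they show that the error grows by a factor of only $O(L)$. To remove this factor, we apply the construction to $r=\Theta(L)$ independent runs of $\cA$ on the same input. This divides the variance by $r$ and multiplies the information cost by at most $r$.

Several ingredients have precedents. Replacing a state by an input consistent with it is used, deterministically, in \cite{FMSSS10}. Our schedule resembles the exponential histogram of \cite{DGIM02}. The pairing of martingales is in the spirit of the forward--backward decomposition for reversible Markov processes \cite{LZ88,NPSS06}.

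\paragraph{Discussion on the model and the remaining gap.}
Some averaging is needed in the definition of memory. Suppose the first update names a uniformly random one of $m$ blocks of the stream, and $f$ is the Index function on $N\gg m$ bits in that block. One copy needs $\Omega(N)$ bits at some time, yet among $m$ copies only $O(\log m)$ are likely to be active at once. So a direct sum theorem for worst-case width is false even for independent updates. A version for the expected memory at \emph{every} time does hold, with loss $O(\log^2n)$; see the end of Section~\ref{sec:ds}.

We do not know whether the factor $\log n$ in Theorem~\ref{thm:ds} is necessary. The theorem is vacuous for functions that need only $O(\log n)$ bits, so it does not replace the bounds for counters in \cite{AHNY22,BGW20}. Multi-pass algorithms, general search problems, and total functions on worst-case inputs also remain open.

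\section{Lower Bounds}
In this section we prove Theorems~\ref{thm:ds} and~\ref{thm:comp}. We first collect properties of the information cost. We then describe the compressed algorithm, bound its memory and its error, and finally apply it to the $k$-fold problem. The distribution $\cD$ is a fixed product distribution. Until Section~\ref{sec:ds}, the algorithm $\cA$ has no public coins.

\subsection{Information cost of a single stream}
For $j\le t$, let
\[
\phi_j(t):=I(M_t;X_j\mid M_{j-1}),\qquad \IC_t(\cA):=\sum_{j\le t}\phi_j(t),
\]
so that $\IC(\cA,\cD)=\sum_t\IC_t(\cA)$. Let $\cA^r$ be the algorithm that maintains $r$ runs of $\cA$ on the same input, with independent coins. Its state is $\vec M_t=(M^1_t,\dots,M^r_t)$.

\begin{lemma}\label{lem:ic}
For all $j\le t$ the following hold.
\begin{enumerate}
\item[(i)] $\phi_j(t)$ is nonincreasing in $t$.
\item[(ii)] $\IC_t(\cA)=H(M_t)-\sum_{j\le t}I(M_t;M_j\mid M_{j-1},X_j)$. In particular $\IC_t(\cA)\le H(M_t)$, as in \cite{BGW20}.
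\item[(iii)] $\IC_t(\cA^r)\le r\IC_t(\cA)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The state $M_{t+1}$ is a function of $M_t$ and of randomness independent of the past, so (i) follows from data processing. For the same reason, $H(M_t\mid M_{j-1},X_j,M_j)=H(M_t\mid M_j)$. Hence
\[
H(M_t\mid M_{j-1})-H(M_t\mid M_j)=\phi_j(t)+I(M_t;M_j\mid M_{j-1},X_j).
\]
Summing over $j\le t$ gives (ii).

For (iii), the states $M^1_j,\dots,M^r_j$ are independent given $(\vec M_{j-1},X_j)$. Superadditivity gives
\[
I(\vec M_t;\vec M_j\mid\vec M_{j-1},X_j)\ \ge\ \sum_{\rho=1}^rI(M^\rho_t;M^\rho_j\mid\vec M_{j-1},X_j)\ =\ r\,I(M_t;M_j\mid M_{j-1},X_j).
\]
The equality holds because, given $(M^\rho_{j-1},X_j)$, the pair $(M^\rho_j,M^\rho_t)$ is independent of the other runs' states at time $j-1$. Since $H(\vec M_t)\le rH(M_t)$, the claim follows from (ii) applied to $\cA^r$ and to $\cA$.
\end{proof}

\subsection{Storing a fictitious history}\label{sec:store}
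Let $W_t:=(X_t,M_t)$, and call $W_{\le t}$ the \emph{history} of $\cA$ at time $t$. The compressed algorithm $\widetilde\cA$ maintains a fictitious history $\widetilde W_{\le t}$, with entries $\widetilde W_j=(\widetilde X_j,\widetilde M_j)$ and $\widetilde M_0=M_0$. It uses two operations.

\begin{description}
\item[\normalfont\textsc{Read}$(t)$.] Set $\widetilde X_t:=X_t$, and compute $\widetilde M_t$ from $\widetilde M_{t-1}$ and $X_t$ by one step of $\cA$ with fresh coins.
\item[\normalfont\textsc{Replay}$(s,t)$.] This operation has two stages.
\begin{enumerate}
\item Redraw $\widetilde W_{(s,t]}$ from the law of $W_{(s,t]}$ conditioned on $W_{\le s}=\widetilde W_{\le s}$ and $M_t=\widetilde M_t$.
\item Keep the new updates $\widetilde X_{(s,t]}$. Redraw $\widetilde M_{(s,t]}$ by running $\cA$ on them from $\widetilde M_s$ with fresh coins.
\end{enumerate}
\end{description}

Each stage of a replay redraws part of the history from its conditional law given the rest. Also, $X_{>t}$ is independent of everything computed so far. By induction, after every operation and every stage at time $t$,
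\begin{equation}\label{eq:law}
(\widetilde W_{\le t},X_{>t})\text{ has the same law as }(W_{\le t},X_{>t}).
\end{equation}

The next lemma connects replays to the information cost.

\begin{lemma}\label{lem:cost}
Let $C$ be the value of $\widetilde M_t$ before \textsc{Replay}$(s,t)$, and let $W'_{\le t}$ be the history after it. For all $s\le u<u'\le t$,
\[
I(C;W'_{(u,u']}\mid W'_{\le u})\le\sum_{j\in(u,u']}\phi_j(t).
\]
\end{lemma}
\begin{proof}
Write $W'_j=(X'_j,M'_j)$. By the chain rule, it suffices to show that $I(C;W'_j\mid W'_{<j})\le\phi_j(t)$ for each $j\in(s,t]$. Stage 2 uses fresh coins. Therefore $M'_j$ is independent of $C$ given $(W'_{<j},X'_j)$, and $M'_{(s,j-1]}$ is independent of $(C,X'_j)$ given $(W'_{\le s},X'_{(s,j-1]})$. It follows that
\[
I(C;W'_j\mid W'_{<j})=I(C;X'_j\mid W'_{\le s},X'_{(s,j-1]}).
\]
By \eqref{eq:law}, applied after stage 1, the triple $(W'_{\le s},X'_{(s,t]},C)$ has the law of $(W_{\le s},X_{(s,t]},M_t)$. With $P:=(W_{\le s},X_{(s,j-1]})$, the last quantity thus equals
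\[
I(M_t;X_j\mid P)\le I(M_t,M_{j-1};X_j\mid P)=I(M_t;X_j\mid M_{j-1},P)=\phi_j(t).
\]
Here we used that $X_j$ is independent of $(P,M_{j-1})$, and that $(X_j,M_t)$ is independent of $P$ given $M_{j-1}$.
\end{proof}

\paragraph{The schedule.}
Define boundaries
\[
b_{-1}(t):=t,\qquad b_h(t):=\max\{0,\ 2^h(\lfloor t/2^h\rfloor-1)\}\quad(h\ge0).
\]
They are nonincreasing in $h$, and $b_{L-1}(t)=0$. The intervals $J_h(t):=(b_{h+1}(t),b_h(t)]$ for $-1\le h\le L-2$ therefore partition $(0,t]$. We call the nonempty ones the \emph{pieces} at time $t$. There are at most $L$ of them. For example, the pieces at time $22$ are $(0,8]$, $(8,16]$, $(16,20]$, $(20,21]$ and $(21,22]$.

At time $t$, let $2^\ell$ be the largest power of two dividing $t$, and let
\[
s(t):=b_{\ell+1}(t)=\max\{0,\ t-3\cdot2^\ell\}.
\]
The algorithm performs \textsc{Read}$(t)$ and then \textsc{Replay}$(s(t),t)$. The replayed interval is the union of the $J_h(t)$ with $h\le\ell$. For $h>\ell$ we have $b_h(t)=b_h(t-1)$, so the pieces to the left of $s(t)$ were also pieces at time $t-1$.

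\begin{lemma}\label{lem:sched}
Each position $j$ lies in at most $2L$ of the intervals $(s(t),t]$. For $j\le t$, let $\tau(j,t)$ be the last time up to $t$ at which $j$ was replayed. Then $\tau(j,t)$ is the same for all $j$ in a piece at time $t$, and $\tau(j,t)-j\ge(t-j)/2$.
\end{lemma}
\begin{proof}
Times with a given value of $\ell$ are $2^{\ell+1}$ apart, and their intervals have length at most $3\cdot2^\ell$. So at most two of them contain $j$, and $\ell$ takes at most $L$ values.

The piece $J_{-1}(t)=\{t\}$ is replayed at time $t$. A piece $J_h(t)$ with $h\ge0$ has had the same endpoints since the last multiple of $2^h$, namely $\tau=b_h(t)+2^h$. It was replayed at time $\tau$ and not afterwards. For $j$ in this piece, $\tau-j\ge2^h>t-\tau$, so $t-j\le2(\tau-j)$.
\end{proof}

\paragraph{The encoding.}
The memory of $\widetilde\cA$ holds one codeword for each piece, listed from left to right. A codeword determines the fictitious history on its piece, given the history to its left and a public seed. The seed is indexed by the piece and the time at which the codeword was written, and all seeds are independent.

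To process $X_t$, the algorithm decodes $\widetilde W_{\le t-1}$, performs \textsc{Read}$(t)$, and erases the codewords to the right of $s(t)$. The outcome $W'$ of the replay depends on the old history only through $\widetilde W_{\le s(t)}$ and $C=\widetilde M_t$. It can therefore be sampled one piece at a time, from left to right. For the piece $(u,u']$ we use Proposition~\ref{prop:sim} with
\[
U=C,\qquad V=W'_{(u,u']},\qquad S=W'_{\le u},
\]
and store the resulting codeword. The seeds are fresh, so this implements \textsc{Replay}$(s(t),t)$ exactly. A replay only changes a suffix made of whole pieces, so the surviving codewords remain valid. For fixed $t$ and fixed seeds, the concatenations of codewords form a prefix-free set.

\begin{lemma}\label{lem:mem}
$\mem(\widetilde\cA,\cD)\le4\IC(\cA,\cD)/n+6L$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:sim} and Lemma~\ref{lem:cost}, the expected length of the memory at time $t$ is at most
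\begin{equation}\label{eq:mem}
2\sum_{j\le t}\phi_j(\tau(j,t))+6L .
\end{equation}
Lemmas~\ref{lem:ic}(i) and~\ref{lem:sched} give $\phi_j(\tau(j,t))\le\phi_j(j+\lceil(t-j)/2\rceil)$. As $t$ ranges from $j$ to $n$, the argument on the right takes each value at most twice. Hence $\sum_t\sum_{j\le t}\phi_j(\tau(j,t))\le2\IC(\cA,\cD)$.
\end{proof}

\subsection{Error of the simulation}
We now compare the final fictitious state $\widetilde M_n$ with the true input $X$. All vectors in this subsection lie in a real Hilbert space. We begin with a general inequality for Markov chains.

\begin{lemma}\label{lem:fb}
Let $\Omega_0,\dots,\Omega_N$ be a Markov chain on finite sets. Let $F$ be a vector-valued function of $\Omega_0$, and let $G_i=g_i(\Omega_i)$ be vectors. Suppose each step $i$ is of one of two types.
\begin{itemize}
\item \emph{Fair:} $\E[G_i\mid\Omega_{i-1}]=G_{i-1}$. In this case let $v_i:=0$.
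\item \emph{Resampling:} $g_i=g_{i-1}$, and for some function $\Pi_i$ of $\Omega_{i-1}$, the variable $\Omega_i$ is a fresh sample from the conditional law of $\Omega_{i-1}$ given $\Pi_i$. In this case let $v_i:=\E\|G_{i-1}-\E[G_{i-1}\mid\Pi_i]\|^2$.
\end{itemize}
Then
\[
\big|\E\ip{F}{G_N-G_0}\big|^2\le\E\big\|F-\E[F\mid\Omega_N]\big\|^2\cdot\sum_{i=1}^Nv_i .
\]
\end{lemma}
\begin{proof}
Let $Y_i:=\E[F\mid\Omega_i]$. The Markov property gives $Y_i=\E[Y_{i-1}\mid\Omega_i]$, so $\E\|Y_{i-1}-Y_i\|^2=\E\|Y_{i-1}\|^2-\E\|Y_i\|^2$. Since $Y_0=F$, summing gives
\begin{equation}\label{eq:back}
\sum_{i=1}^N\E\|Y_{i-1}-Y_i\|^2=\E\|F\|^2-\E\|Y_N\|^2=\E\|F-Y_N\|^2 .
\end{equation}
For a fair step, $\E\ip{F}{G_i-G_{i-1}}=0$. For a resampling step, let $\overline G:=\E[G_{i-1}\mid\Pi_i]$. Then $\E[G_i\mid\Omega_0,\dots,\Omega_{i-1}]=\overline G$, and $\overline G-G_{i-1}$ is a function of $\Omega_{i-1}$. Therefore
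\[
\E\ip{F}{G_i-G_{i-1}}=\E\ip{F}{\overline G-G_{i-1}}=\E\ip{Y_{i-1}}{\overline G-G_{i-1}} .
\]
The variable $\Omega_i$ determines $\Pi_i$, and is independent of $\Omega_{i-1}$ given $\Pi_i$. So $Y_i=\E[Y_{i-1}\mid\Pi_i]$ is a function of $\Pi_i$, and is orthogonal to $\overline G-G_{i-1}$. We may thus replace $Y_{i-1}$ by $Y_{i-1}-Y_i$ in the last expression. This gives
\[
\big|\E\ip{F}{G_i-G_{i-1}}\big|\le\big(v_i\,\E\|Y_{i-1}-Y_i\|^2\big)^{1/2}.
\]
Sum over $i$, and apply the Cauchy--Schwarz inequality and \eqref{eq:back}.
\end{proof}

\begin{lemma}\label{lem:err}
Let $F=F(X)$ be a vector-valued function of the input, and $\psi$ a vector-valued function of the final state of $\cA$. Then
\[
\big|\E\ip{F}{\psi(\widetilde M_n)}-\E\ip{F}{\psi(M_n)}\big|^2
\le2L\cdot\E\big\|F-\E[F\mid\widetilde M_n]\big\|^2\cdot\E\big\|\psi(M_n)-\E[\psi(M_n)\mid X]\big\|^2 .
\]
\end{lemma}
\begin{proof}
Let $g^{(t)}(m,x_{>t})$ be the expected value of $\psi(M_n)$ when $\cA$ is started in state $m$ at time $t$ and fed $x_{>t}$. In a real run,
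\[
Z_t:=g^{(t)}(M_t,X_{>t})=\E[\psi(M_n)\mid X,M_{\le t}]
\]
is a martingale from $Z_0=\E[\psi(M_n)\mid X]$ to $Z_n=\psi(M_n)$. Let $\sigma_j:=\E\|Z_j-Z_{j-1}\|^2$. Then $\sum_j\sigma_j$ is the last factor in the statement, and $\E\|Z_t-Z_s\|^2=\sum_{j\in(s,t]}\sigma_j$.

Let $\Omega_0:=X$. Let $\Omega_1,\Omega_2,\dots$ be the values of $(\widetilde W_{\le t},X_{>t})$ after each read and each stage of each replay. This is a Markov chain. For a value $\Omega_i$ at time $t$, put $G_i:=g^{(t)}(\widetilde M_t,X_{>t})$. The steps are of three kinds.
\begin{itemize}
\item A read is a fair step, by the definition of $g^{(t)}$.
\item By \eqref{eq:law}, stage 1 of \textsc{Replay}$(s,t)$ is a resampling step with $\Pi_i=(\widetilde W_{\le s},\widetilde M_t,X_{>t})$. This determines $G_{i-1}$, so $v_i=0$.
\item By \eqref{eq:law}, stage 2 is a resampling step with $\Pi_i=(\widetilde W_{\le s},\widetilde X_{(s,t]},X_{>t})$. Moreover, $(G_{i-1},\Pi_i)$ has the law of $(Z_t,(W_{\le s},X_{>s}))$, and $\E[Z_t\mid W_{\le s},X_{>s}]=Z_s$. So $v_i=\sum_{j\in(s,t]}\sigma_j$.
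\end{itemize}
By Lemma~\ref{lem:sched}, $\sum_iv_i\le2L\sum_j\sigma_j$. We have $\E\ip{F}{G_0}=\E\ip{F}{\psi(M_n)}$ and $G_N=\psi(\widetilde M_n)$. Finally, $\Omega_N$ determines $\widetilde M_n$, so conditioning on $\widetilde M_n$ in place of $\Omega_N$ can only increase the squared error in estimating $F$. Lemma~\ref{lem:fb} now gives the claim.
\end{proof}

\subsection{Compression and the direct sum theorem}\label{sec:ds}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
If $\cA$ has public coins, we apply the construction to each value of them and average. All the claimed bounds are preserved by averaging, so we may assume that it has none.

Apply the construction of Section~\ref{sec:store} to $\cA^r$. The final fictitious state consists of $r$ final states of $\cA$. The algorithm $\cA'$ picks one of them uniformly, using public coins, and returns its output. The memory bound follows from Lemmas~\ref{lem:ic}(iii) and~\ref{lem:mem}.

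Let $O$ and $O'$ be the outputs of $\cA$ and $\cA'$. Let $F=F(X)$ be any vector-valued function, and let $\chi$ be any map from outputs to vectors. For a final state of $\cA^r$, let $\psi$ be the average of $\chi$ over the $r$ outputs. Given $X$, the $r$ runs are independent, so the conditional variance of $\psi$ is $1/r$ times that of $\chi(O)$. Lemma~\ref{lem:err}, applied to $\cA^r$, gives
\begin{equation}\label{eq:master}
\big|\E\ip{F}{\chi(O')}-\E\ip{F}{\chi(O)}\big|^2\le\frac{2L}{r}\cdot\E\big\|F-\E[F\mid\widetilde M_n]\big\|^2\cdot\E\big\|\chi(O)-\E[\chi(O)\mid X]\big\|^2 ,
\end{equation}
where $\widetilde M_n$ is now the final fictitious state of $\cA^r$.

(a) Let $\chi(y)=e_y$ be orthonormal vectors, and let $F=e_{f(X)}$. If $\delta'$ is the error of $\cA'$, then the left side of \eqref{eq:master} is $(\delta'-\delta)^2$. Conditional expectation minimizes squared error, so the last factor is at most $\E\|e_O-F\|^2=2\delta$. Similarly, using convexity, the middle factor is at most $\E\|F-\psi(\widetilde M_n)\|^2\le\E\|F-e_{O'}\|^2=2\delta'$. Thus
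\[
\delta'-\delta\le\sqrt{8L/r}\,\sqrt{\delta\delta'} .
\]
If $\delta'>\delta$, dividing by $\sqrt{\delta'}$ gives $\sqrt{\delta'}\le(1+\sqrt{8L/r})\sqrt\delta$, as claimed.

(b) Let $\chi(y)=e_y\in\mathbb R^K$, and let $F$ be the indicator vector of the outputs that are correct for $X$. Then $\ip{F}{\chi(y)}$ indicates whether $y$ is correct. Since $\|F\|^2\le K$ and $\|\chi\|=1$, the right side of \eqref{eq:master} is at most $2KL/r$.

(c) Work in $L^2(\mathbb R)$, and put $w:=\gamma\Delta/2$. Let $F$ be the indicator of $[\theta(X)-\Delta-w,\ \theta(X)+\Delta+w]$, and let $\chi(y)$ be $1/(2w)$ times the indicator of $[y-w,y+w]$. The inner product $\ip{F}{\chi(y)}$ lies in $[0,1]$. It equals $1$ when $|y-\theta(X)|\le\Delta$, and $0$ when $|y-\theta(X)|>(1+\gamma)\Delta$. Also $\|F\|^2\|\chi(y)\|^2=1+2/\gamma\le3/\gamma$, so the right side of \eqref{eq:master} is at most $6L/(\gamma r)$.
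\end{proof}

It remains to embed one stream among $k$. This step is standard \cite{BGW20,AHNY22}.

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Let $\cB$ solve the $k$-fold problem with average memory $S$. Let $M_t$ be its states and $X^1,\dots,X^k$ its streams. Define $\cA$ as follows. It picks $i\in[k]$ uniformly with public coins, uses its own input as stream $i$, and runs $\cB$. It samples the other $k-1$ updates at time $t$ with fresh private coins, which is possible because $\cD$ is a product distribution. It returns the $i$th answer, so its error is at most $\delta$.

Condition throughout on the public coins of $\cB$. The updates $X^1_j,\dots,X^k_j$ are independent given $M_{j-1}$. By superadditivity and Lemma~\ref{lem:ic}(ii),
\begin{equation}\label{eq:embed}
\IC_t(\cA)=\frac1k\sum_{i=1}^k\sum_{j\le t}I(M_t;X^i_j\mid M_{j-1})\le\frac{\IC_t(\cB)}k\le\frac{\E|M_t|}k .
\end{equation}
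Hence $\IC(\cA,\cD)/n\le S/k$. Theorem~\ref{thm:comp}(a) now gives, for every $r\ge1$,
\[
\Mem_{(1+\sqrt{8L/r})^2\delta}(f,\cD)\le\frac{4rS}k+6L .
\]
For the first bound take $r=\lceil72L/\eta^2\rceil$. Then $4r\le300L/\eta^2$, and the error grows by a factor of at most $(1+\eta/3)^2\le1+\eta$. For the second take $r=1$, and note that $(1+\sqrt{8L})^2\le15L$.
\end{proof}

Inequality \eqref{eq:embed} does not depend on the task. So a $k$-fold algorithm with average memory $S$ also yields a single-stream algorithm with average memory $4rS/k+6L$ and the guarantees (b) and (c).

The proof also controls each time separately. In \eqref{eq:mem}, the time $\tau(j,t)$ takes at most $L$ values as $j$ varies, and these do not depend on the algorithm. Suppose $\cB$ uses at most $S$ bits in expectation at every time. Then by Lemma~\ref{lem:ic}(iii) and \eqref{eq:embed}, the single-stream algorithm uses at most $2LrS/k+6L$ bits in expectation at every time.

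\section{Upper bounds}
Running $k$ separate copies gives $\Mem^k_\delta(f,\cD)\le k\,\Mem_\delta(f,\cD)$, so Theorem~\ref{thm:ds} is tight up to its logarithmic terms. In this section we show that correlated updates allow a much better upper bound, and prove Theorem~\ref{thm:sep}.

The idea is to give the algorithm hints about data it saw earlier. The hints are usually right, but each must be used immediately. With many streams, a short checksum corrects the few wrong hints that arrive at the same moment, as in Slepian--Wolf coding~\cite{SW73}. With one stream the hints arrive one at a time, and such causal side information is known to be much less useful~\cite{WE06}.

\subsection{Sharing memory between correlated streams}
Let $m$ be large, and put $d:=\lceil3\log m\rceil$ and $n:=d(2m+1)$. A \emph{segment} consists of $2m+1$ updates:
\begin{enumerate}
\item a vector $a=(a_1,\dots,a_m)\in[m]^m$;
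\item $m$ blank updates;
\item for $j=1,\dots,m$, a pair $(h_j,B_j)$ consisting of a \emph{hint} $h_j\in[m]$ and a table $B_j\colon[m]\to\{0,1\}$.
\end{enumerate}
The hint $h_j$ is \emph{wrong} if $h_j\ne a_j$. The \emph{value} of the segment is $\bigoplus_jB_j(a_j)$. A \emph{row} is a sequence of $d$ segments, and its value is the XOR of their values. An input to $f$ consists of $m^2$ rows, presented in parallel as one stream of $n$ updates. We are promised that all rows have the same value, and that at each time at most $2m$ rows have a wrong hint. The function $f$ is the common value.

\begin{proof}[Proof of Theorem~\ref{thm:sep}(b)]
For each of the $n$ streams, choose one row uniformly and independently, and ignore the other rows. At any time, each chosen row has a wrong hint with probability at most $2/m$, independently of the others. Let $\kappa:=\lceil12n/m+2\log n\rceil=O(\log n)$. This is at least six times the expected number of wrong hints. By the Chernoff bound, more than $\kappa$ hints are wrong at a given time with probability at most $2^{-\kappa}\le n^{-2}$. So with probability at least $1-1/n$ this never happens.

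Let $\mathbb F$ be a prime field of size between $n$ and $2n$, and view $[m]$ as a subset of it. Let $V$ be a $2\kappa\times n$ Vandermonde matrix over $\mathbb F$ with distinct nodes. Any $2\kappa$ of its columns are independent, so a vector $z$ with at most $\kappa$ nonzero entries is determined by $Vz$.

At the start of a segment, let $\vec a_j\in\mathbb F^n$ list the values $a_j$ of the $n$ chosen rows. Store $V\vec a_j$ for every $j\in[m]$. When the vector of hints $\vec h_j$ arrives, compute $V(\vec a_j-\vec h_j)$ and recover $\vec a_j$. Then add $B_j(a_j)$ to a running XOR for each stream. The checksums take $O(m\kappa\log n)=O(n\log n)$ bits. The row indices and running XORs take another $O(n\log n)$ bits.
\end{proof}

\subsection{A single stream cannot use the hints}
Let $\lambda$ be the following distribution on segments. The vector $a$, the tables, and an index $J\in[m]$ are uniform and independent. The hint $h_J$ is uniform and independent of these, and $h_j=a_j$ for $j\ne J$. For a bit $b$ and a random variable $N$, the \emph{bias of $b$ given $N$} is $\E\big|\E[(-1)^b\mid N]\big|$. Giving more information never decreases the bias.

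\begin{lemma}\label{lem:seg}
Suppose a deterministic algorithm reads one segment, and satisfies $\sum_t|M_t|\le\Gamma$ on every input. Under $\lambda$, the bias of the value given the final state is at most $3\sqrt\Gamma/m$.
\end{lemma}
\begin{proof}
After one of the $m$ blank updates, the state $S=S(a)$ has $H(S)\le\E|S|\le\Gamma/m$. Let $\epsilon_j$ be the expected total variation distance between the law of $a_j$ given $(S,a_{<j})$ and the uniform distribution. Since $\sum_jI(a_j;S\mid a_{<j})\le H(S)$, Pinsker's inequality and concavity give
\begin{equation}\label{eq:eps}
\frac1m\sum_j\epsilon_j\le\sqrt{\frac{\Gamma}{2m^2}} .
\end{equation}

Let $\lambda_j$ be $\lambda$ conditioned on $J=j$, and let $\lambda_0$ be the distribution in which every hint equals $a_j$. Let $N_j$ be the state after reading $(h_j,B_j)$, and put $C_j:=(S,a_{<j},B_{<j},h_j)$. Under both $\lambda_j$ and $\lambda_0$ we have $N_j=\Phi_j(C_j,B_j)$ for the same function $\Phi_j$, and $B_j$ is uniform and independent of $(a,h,B_{\ne j})$.

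For a uniform table $B$, let $\beta_j(c,u)\in[0,1]$ be the bias of $B(u)$ given $\Phi_j(c,B)$. Pinsker's inequality gives $I(B(u);\Phi_j(c,B))\ge\beta_j(c,u)^2/2$. By superadditivity and concavity,
\begin{equation}\label{eq:index}
\overline\beta_j(c):=\frac1m\sum_{u\in[m]}\beta_j(c,u)\le\sqrt{\frac{2H(\Phi_j(c,B))}m} .
\end{equation}

When $J=j$, reveal $j$, $a$, $h$, $B_{\ne j}$ and $N_j$. These determine the final state and every term of the value except $B_j(a_j)$. The bias in the statement is therefore at most $\frac1m\sum_j\E_{\lambda_j}\beta_j(C_j,a_j)$.

Under $\lambda_j$, the law of $a_j$ given $C_j$ is its law given $(S,a_{<j})$. Replacing $a_j$ by a uniform index thus changes the expectation by at most $\epsilon_j$. Also, the laws of $C_j$ under $\lambda_j$ and $\lambda_0$ differ only in whether $h_j$ is uniform or equal to $a_j$, so they are at total variation distance $\epsilon_j$. With \eqref{eq:index}, we obtain
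\[
\E_{\lambda_j}\beta_j(C_j,a_j)\le\epsilon_j+\E_{\lambda_j}\overline\beta_j(C_j)\le2\epsilon_j+\E_{\lambda_0}\overline\beta_j(C_j)\le2\epsilon_j+\sqrt{\frac{2\E_{\lambda_0}|N_j|}m}.
\]
Average over $j$, using \eqref{eq:eps} and $\sum_j\E_{\lambda_0}|N_j|\le\Gamma$. The result is at most $2\sqrt{2\Gamma}/m\le3\sqrt\Gamma/m$.
\end{proof}

We finish with a hybrid argument over the rows and an XOR argument over the segments. The latter is a one-pass form of the streaming XOR lemma of \cite{AN21}, adapted to average memory.

\begin{proof}[Proof of Theorem~\ref{thm:sep}(a)]
Under $\lambda^d$, the value of a row is uniform and independent of all the vectors $a$, indices $J$ and hints. Let $\cD_0$ be the distribution that picks a uniform bit $z$, and then draws $m^2$ independent rows from $\lambda^d$ conditioned on having value $z$. At a given time, the number of wrong hints is dominated by a binomial variable with mean $m$. So the promise fails with probability at most $ne^{-m/3}=o(1)$. Let $\cD$ be $\cD_0$ conditioned on the promise.

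Suppose an algorithm has error at most $1/3$ and average memory at most $cm$ on $\cD$, where $c>0$ is a small constant. Let $\cG$ be the event $\sum_t|M_t|\le100cmn$, and put $Q:=\one_\cG\cdot(-1)^{\text{output}}$. By Markov's inequality, $\E_\cD[(-1)^zQ]\ge1/3-1/100$. For large $m$ it follows that
\[
\E_{\cD_0}[Q\mid z=0]-\E_{\cD_0}[Q\mid z=1]\ge1/2 .
\]
Change the value of the rows from $0$ to $1$, one row at a time. One of these changes decreases $\E Q$ by at least $1/(2m^2)$. Fixing the other rows and all coins suitably, we obtain a deterministic algorithm reading a single row, for which
\begin{equation}\label{eq:adv}
\E_{\lambda^d}\big[(-1)^{\val}Q\big]\ge\frac1{4m^2},
\end{equation}
where $\val$ is the value of that row.

Let $D_i$ record the state at the end of segment $i$ and the sum of $|M_t|$ over that segment, and let $D_0$ be the initial state. The variable $Q$ is a function of $D_1,\dots,D_d$. Each $D_i$ is a function of $D_{i-1}$ and segment $i$. Therefore, given all the records, the segments are independent, and the law of segment $i$ depends only on $(D_{i-1},D_i)$. Let $\val_i$ be the value of segment $i$, and put $\alpha_i:=\big|\E[(-1)^{\val_i}\mid D_{i-1},D_i]\big|$. The left side of \eqref{eq:adv} is then at most $\E[\one_\cG\prod_i\alpha_i]$.

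Call a segment \emph{cheap} if its sum of $|M_t|$ is at most $600cm^2$. This threshold is at least $2\cdot100cmn/d$, so on $\cG$ at least half of the segments are cheap. We claim that
\begin{equation}\label{eq:cheap}
\E\big[\one[\text{segment $i$ is cheap}]\cdot\alpha_i\ \big|\ D_{<i}\big]\le1/16 .
\end{equation}
To see this, fix $D_{<i}$. Modify the algorithm on segment $i$ so that it also stores its running sum of $|M_t|$, and moves to an absorbing one-bit state once that sum would exceed $600cm^2$. On every input, the modified algorithm has total memory at most $\Gamma=600cm^2+O(m\log m)$. This is at most $(m/48)^2$ for small $c$ and large $m$. On cheap segments its final state is exactly $D_i$, so \eqref{eq:cheap} follows from Lemma~\ref{lem:seg}.

Let $\xi_i:=4\alpha_i$ if segment $i$ is cheap, and $\xi_i:=1/4$ otherwise. On $\cG$ we have $\prod_i\alpha_i\le\prod_i\xi_i$. By \eqref{eq:cheap}, $\E[\xi_i\mid D_{<i}]\le1/2$. Hence
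\[
\E\Big[\one_\cG\prod_i\alpha_i\Big]\le2^{-d}\le m^{-3},
\]
which contradicts \eqref{eq:adv} for $m>4$. We conclude that $\Mem_{1/3}(f,\cD)\ge cm=\Omega(n/\log n)$.
\end{proof}

\end{document}
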